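\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\Q{\mathbb Q}
\newcommand\U{\mathrm U}
\newcommand\Kc{\mathcal K}
\newcommand\Bc{\mathcal B}
\newcommand\Cc{\mathcal C}
\newcommand\Ec{\mathcal E}
\newcommand\Ms{\mathsf M}
\newcommand\mf{\mathfrak m}
\newcommand\ct{\mathrm{ct}}
\newcommand\rk{\mathrm{rk}}
\newcommand\tr{\mathrm{tr}}
\newcommand\dist{\mathrm{dist}}

\title{The threshold singularities of the one-dimensional Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
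\maketitle

\begin{abstract}
We determine the dynamical response of the Lieb--Liniger gas near the bottom of its spectrum at fixed momentum. For every repulsive coupling, and for all momenta of Lieb's hole branch outside a finite set, the integrated dynamical structure factor and the two integrated spectral functions follow a power law. The amplitudes are positive, and the exponents are the momentum-dependent ones predicted by Imambekov and Glazman from the theory of nonlinear Luttinger liquids. The proof carries over to Bethe states the highest weights/partitions correspondence used by Lemoine and Ma\"ida for the heat trace on classical groups. It turns the sum over excited states into an expectation over two random partitions, under $z$-measures whose parameters depend on the partitions themselves.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $c,\rho>0$, let $N\geq2$ be an integer, and put $L=N/\rho$. The Lieb--Liniger Hamiltonian \cite{LL}
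\[
H_n=-\sum_{j=1}^n\frac{\partial^2}{\partial x_j^2}+2c\sum_{i<j}\delta(x_i-x_j)
\]
acts on symmetric functions on $(\R/L\Z)^n$ and commutes with the total momentum. We write $\Psi$ for the normalized ground state of $H_N$, $E_0$ for its energy, and $h$ for the chemical potential at density $\rho$. From the Bose field $\psi$ we form three local operators, indexed by the number $\tau$ of particles they create:
\[
O_{-1}=\psi(0),\qquad O_0=\psi^*(0)\psi(0),\qquad O_1=\psi^*(0).
\]
For $k\in\frac{2\pi}L\Z$, the \emph{integrated response} of type $\tau$ is
\begin{equation}\label{eq:S}
S_N^\tau(k,\omega)=L\sum_\Phi|\langle\Phi,O_\tau\Psi\rangle|^2\,\mathbf 1_{\{E_\Phi-E_0-\tau h\leq\omega\}},
\end{equation}
where $\Phi$ runs over an orthonormal eigenbasis of $H_{N+\tau}$ in the sector of momentum $k$, and $E_\Phi$ is the eigenvalue. Up to normalization, the derivative of \eqref{eq:S} in $\omega$ is the \emph{dynamical structure factor} if $\tau=0$, and the particle or hole part of the \emph{spectral function} if $\tau=\pm1$.

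\subsection{Large-$N$ response near the threshold}

Lieb \cite{Lieb} found a branch of excitations with energy $\omega_0(k)$, $0<k<2\pi\rho$, obtained by making one hole in the Fermi sea of Bethe roots. Imambekov and Glazman \cite{IG} predicted in 2008 that each response function starts at $\omega_0(k)$ like $(\omega-\omega_0(k))^{\Delta_\tau(k)-1}$. The exponent varies with $k$ and $c$, and is given by a linear integral equation, see \eqref{eq:exponent}. Our main result proves this law in integrated form.

\begin{theorem}[See Theorem~\ref{thm:detailed}]\label{thm:main}
Let $c,\rho>0$ and $\tau\in\{-1,0,1\}$. For all $k\in(0,2\pi\rho)$ outside a finite set, there is $A_\tau(k)>0$ such that, if $k_N\in\frac{2\pi}L\Z$ and $k_N=k+O(1/N)$,
\[
\lim_{\delta\downarrow0}\ \limsup_{N\to\infty}\left|\frac{S_N^\tau(k_N,\omega_0(k)+\delta)}{A_\tau(k)\,\delta^{\Delta_\tau(k)}}-1\right|=0.
\]
Moreover, $S_N^\tau(k_N,\omega)=0$ for $\omega<\omega_0(k)-C/N$, with $C$ independent of $N$.
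\end{theorem}

The thermodynamic limit is taken first, and the coupling is arbitrary. The detailed version also allows $\delta$ to tend to zero with $N$, as long as $N\delta\to\infty$.

The statement has some limits. The exceptional set consists of the zeros of a Fredholm determinant and of the momenta at which one of three phase shifts is an integer, and we do not determine the behavior there. We also leave aside the momenta $k\geq2\pi\rho$, and the singularities predicted in \cite{IG} \emph{inside} the continuum, such as the one along Lieb's particle branch.

\subsection{Nonlinear Luttinger liquids and form factor sums}

The threshold lies at a finite energy above the ground state, so conformal field theory does not describe it. The accepted explanation treats the hole as a mobile impurity coupled to the two Fermi points. It was proposed by Pustilnik, Khodas, Kamenev and Glazman \cite{PKKG,KPKG} and combined with the Bethe ansatz in \cite{PWA,CP,IG}; see the review \cite{ISG}. These works start from an effective Hamiltonian.

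On the microscopic side, the terms of \eqref{eq:S}, called form factors, are given by determinants \cite{Sla,CCS,Koz11}. Their asymptotics are known for a fixed number of particles and holes \cite{Sla,KKMST1,Koz11,SPCI}. The work closest to ours is that of Kitanine, Kozlowski, Maillet, Slavnov and Terras \cite{KKMST2,KKMST3}. They recover the exponents and amplitudes by keeping the states expected to dominate and replacing each term by its limit, without estimating the error. Later analyses \cite{Koz15,Koz21} assume the convergence of a series. To our knowledge, the threshold law had not been proved at any finite coupling.

Two things are needed to obtain a proof. One must identify all the states below $\omega_0(k)+\delta$. One must then add up their weights, although each weight contains a power of $N$ whose exponent changes by $O(\delta)$ from one state to another. Freezing this exponent costs a factor $N^{O(\delta)}$, which is useless when $N\to\infty$ at fixed $\delta$.

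\subsection{From the heat trace to the Bose gas}

Lemoine and Ma\"ida \cite{LM}, building on \cite{GT,Lem}, encode a highest weight of $\U(N)$ by an integer and two partitions $\alpha,\beta$. The Casimir number is then expressed by the sizes and contents of the partitions, and it dominates $|\alpha|+|\beta|$ uniformly. The heat trace becomes an expectation over random partitions, to which moment bounds apply.

At $c=\infty$, the operator $H_n$ is, up to constants, the Laplacian on central functions of $\U(n)$, and at finite $c$ its eigenfunctions keep the same labels. We therefore follow the chain
\[
\text{Bethe states}\leftrightarrow\text{highest weights}\leftrightarrow\text{one hole and two partitions}\leftrightarrow z\text{-measures}.
\]
The Casimir bound is replaced by Proposition~\ref{prop:loc}, which rests on the concavity of $\omega_0$. The form factors are estimated box by box, uniformly for partitions of size up to a small multiple of $N$ (Proposition~\ref{prop:ff}). This produces the $z$-measures $\Ms^\nu$ of Kerov, Olshanski and Vershik \cite{KOV,BO}, whose weights also underlie the summation formula of \cite{KKMST2}. The variable exponent is handled by the following result.

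\begin{theorem}[See Theorem~\ref{thm:z}]
Let $\nu(\alpha)$ take its values in a fixed compact interval not containing $0$, and be a $\zeta$-Lipschitz function of the rescaled distribution of the contents of $\alpha$, with $\zeta\leq1$. Then $\sum_{\alpha\vdash m}\Ms^{\nu(\alpha)}(\alpha)=1+O(\zeta)$, uniformly in $m$.
\end{theorem}

\section{Bethe states, highest weights and partitions}

This section describes the states near the threshold. We recall the Bethe ansatz and define the exponents, prove a stability estimate for the Bethe equations, and then pass to partitions. We fix $\tau$, $k\in(0,2\pi\rho)$ and a sequence $k_N=k+O(1/N)$ in $\frac{2\pi}L\Z$. Constants may depend on these data and on $c,\rho$, but not on $N$ or on the state, and $N$ is large.

\subsection{Bethe ansatz and dressed quantities}

Put $\theta(x)=2\arctan(x/c)$, $K=\theta'$ and $\mathbb L_n=\Z+\frac{n+1}2$. We use the following results of \cite{LL,YY,Dor}. For each $J\subset\mathbb L_n$ with $n$ elements there are unique real numbers $(\mu_s)_{s\in J}$ such that
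\[
\xi_J(\mu_s)=2\pi s,\qquad\text{where}\quad\xi_J(x)=Lx+\sum_{s\in J}\theta(x-\mu_s).
\]
The associated normalized Bethe functions $\Phi_J$ form an orthonormal eigenbasis of $H_n$, with energy $\sum\mu_s^2$ and momentum $P(J)=\sum\mu_s=\frac{2\pi}L\sum_{s\in J}s$. The ground state $\Psi$ corresponds to $I=\{j-\frac{N+1}2:1\leq j\leq N\}$, and we call its roots $\lambda_1<\dots<\lambda_N$.

For $q>0$ let $\Kc f(x)=\frac1{2\pi}\int_{-q}^qK(x-y)f(y)\,dy$. This operator preserves positivity and has norm $\theta(q)/\pi<1$ on $C[-q,q]$. The dressed charge, energy, phase and momentum are defined on $\R$ by
\begin{gather*}
Z=1+\Kc Z,\qquad\varepsilon=x^2-h+\Kc\varepsilon,\qquad\phi(\cdot,y)=\frac{\theta(\cdot-y)}{2\pi}+\Kc\phi(\cdot,y),\\
p(x)=\int_0^xZ=x+\frac1{2\pi}\int_{-q}^q\theta(x-y)Z(y)\,dy.
\end{gather*}
The conditions $p(q)=\pi\rho$ and $\varepsilon(\pm q)=0$ determine $q$ and $h$. The rapidity $t\in(-q,q)$ of the hole and Lieb's branch are given by
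\[
p(t)=\pi\rho-k,\qquad\omega_0(k)=-\varepsilon(t).
\]
Finally, we define the shift function and the exponent:
\begin{equation}\label{eq:exponent}
\begin{gathered}
F=\Big(1+\frac\tau2\Big)\phi(\cdot,q)+\frac\tau2\phi(\cdot,-q)-\phi(\cdot,t),\qquad G=F-\frac\tau2,\\
\nu_+=1-G(q),\qquad\nu_-=\tau+G(-q),\qquad\Delta_\tau(k)=\nu_+^2+\nu_-^2.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:convex}
The velocity $v=\varepsilon'/Z$ satisfies $v'\geq2/Z$ on $\R$.
\end{lemma}

\begin{proof}
Since $\varepsilon(\pm q)=0$, an integration by parts gives $Zv=2x+\Kc(Zv)$. For $r\in[0,1]$, let $v_r$ solve $(1+r\Kc Z)v_r=2x+r\Kc(Zv_r)$. This is a fixed point equation for a contraction of $C[-q,q]$. Hence $v_r$ is continuous in $r$ with values in $C^1[-b,b]$ for any $b\geq q$, and $v_0=2x$, $v_1=v$. Differentiating,
\[
(1+r\Kc Z(x))\,v_r'(x)=2+\frac r{2\pi}\int_{-q}^qK'(x-y)Z(y)\big(v_r(y)-v_r(x)\big)dy.
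\]
The factor $K'(x-y)$ has the sign of $y-x$. So if $v_r'\geq0$ on $[-b,b]$, then $v_r'\geq2/Z$ there. The set of such $r$ is therefore open and closed, and it contains $0$.
\end{proof}

Thus $\varepsilon\circ p^{-1}$ is even and uniformly convex, and vanishes at $\pm\pi\rho$. The function $\omega_0$ is uniformly concave on $[0,2\pi\rho]$ and symmetric about $\pi\rho$. Its slopes at $0$ and $k$ are $v_F=v(q)$ and $u=v(t)$, and $|u|<v_F$.

\subsection{Counting functions}

Call $\xi$ \emph{admissible} if $\xi(x)=Lx+\int\theta(x-y)\,dm(y)$ for a positive measure $m$ of mass at most $2N$. Then $x_\xi(s)=\xi^{-1}(2\pi s)$ satisfies $x_\xi'\asymp1/N$ and $x_\xi^{(r)}=O(N^{-r})$ for each $r\geq1$, and $|x_\xi|$ is bounded by a constant $b$ on $[-4N,4N]$. The functions $\xi_J$ and $Lp$ are admissible, and we write $x_J$ and $x_0$ for the corresponding $x_\xi$.

\begin{lemma}\label{lem:stab}
If $\xi$ is admissible, $J\subset[-N,N]$ and $|J|\leq2N$, then
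\[
\|\xi_J-\xi\|_\infty\leq C\sup_x\Big|Lx+\sum_{s\in J}\theta(x-x_\xi(s))-\xi(x)\Big|.
\]
\end{lemma}

\begin{proof}
Let $2\pi D=\|\xi_J-\xi\|_\infty$. Then $D\leq2N$ and $x_\xi(s-D)\leq\mu_s\leq x_\xi(s+D)$. For fixed $x$, the function $g(s)=\theta(x-x_\xi(s))$ is decreasing, so
\begin{align*}
\Big|\sum_{s\in J}\big(\theta(x-\mu_s)-g(s)\big)\Big|&\leq\max_\pm\int_0^D\sum_{s\in J}|g'(s\pm y)|\,dy\\
&\leq D\int_{-4N}^{4N}(|g'|+|g''|)\leq D\Big(2\theta(b)+\frac CN\Big).
\end{align*}
As $2\theta(b)<2\pi$, this term can be absorbed in $2\pi D$.
\end{proof}

We have $Lp(x)=Lx+\int_{-N/2}^{N/2}\theta(x-x_0(s))\,ds$. The midpoint rule and Lemma~\ref{lem:stab} give
\begin{equation}\label{eq:ground}
\|\xi_I-Lp\|_\infty=O(1/N),\qquad\lambda_j=x_0\big(j-\tfrac{N+1}2\big)+O(N^{-2}).
\end{equation}
From now on $n=N+\tau$, and $\omega(J)=\sum\mu_s^2-E_0-\tau h$. The next lemma is a finite-volume form of the usual dressing of energy and momentum. It holds for all states.

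\begin{lemma}\label{lem:EP}
Let $J\subset\mathbb L_n$ have $n$ elements, and put $s_\pm=\xi_J(\pm q)/2\pi$. Then
\begin{align*}
\omega(J)&=\sum_{s\in J}\varepsilon(x_J(s))-\int_{s_-}^{s_+}\varepsilon(x_J(s))\,ds+O(1/N),\\
P(J)&=\sum_{s\in J}p(x_J(s))-\int_{s_-}^{s_+}p(x_J(s))\,ds+\pi\rho(s_++s_-).
\end{align*}
\end{lemma}

\begin{proof}
Summing the equations for $\varepsilon$ and $p$ over the roots gives
\[
\sum(\mu_s^2-h)=\sum\varepsilon(\mu_s)-\int_{-q}^q\varepsilon\,\frac{\xi_J'-L}{2\pi},\qquad\sum\mu_s=\sum p(\mu_s)+\int_{-q}^q\frac{p'\xi_J}{2\pi}.
\]
Integrate the second identity by parts. From the first, subtract the same identity for $I$, in which the sum and the integral against $\xi_I'$ differ by $O(1/N)$, by \eqref{eq:ground} and the midpoint rule.
\end{proof}

\subsection{Bethe states/partitions correspondence}

The content $\ct(\square)$ of a box of a partition is its column index minus its row index. Let $\kappa_\alpha=|\alpha|^{-1}\sum_{\square\in\alpha}\delta_{\ct(\square)/|\alpha|}$, with $\kappa_\varnothing=\delta_0$, and define a pseudo-distance on partitions by
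\[
\dist(\alpha,\alpha')=\sum_{r\geq1}r^{-3}\Big|\int e^{iry}\,d(\kappa_\alpha-\kappa_{\alpha'})(y)\Big|.
\]
On pairs of partitions we add the two distances. Extending $f\in C^3[-1,1]$ to a $2\pi$-periodic function shows that
\begin{equation}\label{eq:dual}
|\kappa_\alpha(f)-\kappa_{\alpha'}(f)|\leq C\|f\|_{C^3}\,\dist(\alpha,\alpha').
\end{equation}

Let $\Bc$ be the block of $n+1$ consecutive sites of $\mathbb L_n$ from $b_-=-\frac{n-1}2$ to $b_+=\frac{n+1}2$. Take two partitions for which
\[
\eta=(|\alpha|+|\beta|+1)/N
\]
is small. Move the $i$-th site from the top up by $\alpha_i$, and the $i$-th site from the bottom down by $\beta_i$. The resulting set $\tilde J$ consists of the shifted coordinates of the highest weight $[\alpha,\beta]_{n+1}=(\alpha_1,\alpha_2,\dots,0,\dots,-\beta_2,-\beta_1)$ of $\U(n+1)$, as in \cite{LM}. For any function $g$,
\begin{equation}\label{eq:box}
\sum_{\tilde J}g-\sum_\Bc g=\sum_{\square\in\alpha}\big[g(b_++\ct+1)-g(b_++\ct)\big]+\sum_{\square\in\beta}\big[g(b_--\ct-1)-g(b_--\ct)\big].
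\end{equation}
We now remove one site, chosen so that the momentum is exactly $k_N$:
\[
J(\alpha,\beta)=\tilde J\setminus\{s_*\},\qquad s_*=b_+-\frac{Lk_N}{2\pi}+|\alpha|-|\beta|.
\]
Note that $x_0(s_*)=t+O(\eta)$. For $J=J(\alpha,\beta)$ we set
\[
\sigma_J=\sum_{s\in J}\delta_{\mu_s}-\sum_{j=1}^N\delta_{\lambda_j},\qquad F_J(x)=\frac{\xi_J(x)-\xi_I(x)}{2\pi}=\frac{\sigma_J(\theta(x-\cdot))}{2\pi},\qquad G_J=F_J-\frac\tau2.
\]
The limit of $\sigma_J$ will be
\[
\sigma(f)=\sigma^0(f)-\int_{-q}^qFf',\qquad\text{where}\quad\sigma^0=\Big(1+\frac\tau2\Big)\delta_q+\frac\tau2\delta_{-q}-\delta_t.
\]

\begin{proposition}\label{prop:stable}
Let $J=J(\alpha,\beta)$ with $\eta$ small.
\begin{enumerate}
\item The roots lie within $O(\eta)$ of $[-q,q]$. With norms taken on $[-q-1,q+1]$, we have $|\sigma_J(f)|\leq C\|f\|_{C^1}$ and $|\sigma_J(f)-\sigma(f)|\leq C\eta\|f\|_{C^2}$. In particular $F_J=F+O(\eta)$, and likewise for each derivative.
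\item If $J'=J(\alpha',\beta')$ with $|\alpha'|=|\alpha|$ and $|\beta'|=|\beta|$, then
\[
\|F_J-F_{J'}\|_\infty\leq C\eta\big(\dist(\alpha,\alpha')+\dist(\beta,\beta')\big).
\]
\item $\displaystyle\omega(J)=\omega_0(k)+\frac{2\pi}L\big((v_F-u)|\alpha|+(v_F+u)|\beta|\big)+O(\eta^2+1/N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:ground}, \eqref{eq:box} and the midpoint rule, $\sum_Jf(x_0(s))-\sum_jf(\lambda_j)$ is $O(\|f\|_{C^1})$ and equals $\sigma^0(f)+O(\eta\|f\|_{C^2})$. Lemma~\ref{lem:stab} then gives $\xi_J-Lp=O(1)$, so $\mu_s=x_0(s)+O(1/N)$. This locates the roots and proves the first bound, which implies that the derivatives of $F_J$ are bounded. Expanding $\xi_J(\mu_s)=Lp(x_0(s))$, we get
\[
\mu_s-x_0(s)=-F_J(x_0(s))\,x_0'(s)+O(N^{-2}),
\]
and hence $\sigma_J(f)=\sigma^0(f)-\int_{-q}^qF_Jf'+O(\eta\|f\|_{C^2})$. For $f=\theta(x-\cdot)$ this reads $(1-\Kc)(F_J-F)=O(\eta)$, and the first item follows.

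For the second item, apply Lemma~\ref{lem:stab} with $\xi=\xi_{J'}$. We must bound $\sum_Jg-\sum_{J'}g$ for $g(s)=\theta(x-x_{J'}(s))$. The two states have the same $s_*$. By \eqref{eq:box}, the first partitions contribute $\kappa_\alpha(f)-\kappa_{\alpha'}(f)$, where $m=|\alpha|$ and $f(y)=m[g(b_++my+1)-g(b_++my)]$. As $\|f\|_{C^3}=O(\eta)$, we conclude by \eqref{eq:dual}. The second partitions are treated in the same way.

For the third item, use Lemma~\ref{lem:EP}. Here $s_\pm=b_\pm+O(1)$, and $\varepsilon\circ x_J$ vanishes at $s_\pm$, so its sum over $\Bc$ cancels the integral up to $O(1/N)$. Since $\xi_J'=LZ+O(1)$, each box in \eqref{eq:box} contributes $\frac{2\pi}L(v_F+O(\eta))$. The hole contributes $-\varepsilon(x_J(s_*))=\omega_0\big(k-\frac{2\pi}L(|\alpha|-|\beta|)\big)+O(1/N)$, which we expand to first order.
\end{proof}

The final result of this section says that there are no other states near the threshold.

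\begin{proposition}\label{prop:loc}
Let $\delta\geq1/N$ be small enough. Every $J$ with $n$ elements, $P(J)=k_N$ and $\omega(J)\leq\omega_0(k)+\delta$ equals $J(\alpha,\beta)$ for a unique pair with $|\alpha|+|\beta|\leq CN\delta$.
\end{proposition}

\begin{proof}
Let $\Sigma=\mathbb L_n\cap[s_-,s_+]$. Call the elements of $J\setminus\Sigma$ particles and those of $\Sigma\setminus J$ holes. Attach each of them to a side $\pm$, for the moment the sign of $x_J(s)$. Put $w_s=p(x_J(s))\mp\pi\rho$ for a particle and $w_s=\pm\pi\rho-p(x_J(s))$ for a hole. Lemma~\ref{lem:EP}, the midpoint rule on $\Sigma$ and the relation $|J|=n$ give
\begin{equation}\label{eq:ph}
\omega(J)=\sum_{s\in J\triangle\Sigma}|\varepsilon(x_J(s))|+O(1/N),\qquad k=\sum_{s\in J\triangle\Sigma}w_s+2\pi\rho\,(a-b_-)+O(1/N),
\end{equation}
where $a=\min\Sigma-\#\{\text{particles of side }-\}+\#\{\text{holes of side }-\}$. The number $a-b_-$ is an integer, and \eqref{eq:ph} holds for any choice of sides.

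By Lemma~\ref{lem:convex}, a hole has energy $\omega_0(|w_s|)$, with $|w_s|\leq\pi\rho$, and a particle has energy at least $v_F|w_s|$. The function $\ell(w)=\omega_0(w)/w$ is positive on $[0,\pi\rho]$, starts at $v_F$, and has derivative bounded above by a negative constant. Let $w$ be the largest $|w_s|$ among the holes, or $0$ if there is none, and let $k'=\min(k,2\pi\rho-k)$. By \eqref{eq:ph} we have $\sum|w_s|\geq k'-C/N$, and therefore
\[
k'\ell(k')+\delta\geq\omega(J)\geq\ell(w)\sum|w_s|-C/N\geq k'\ell(w)-C'/N.
\]
It follows that $w\geq k'-C\delta$. So one hole $s_0$ has energy at least $\omega_0(k)-C\delta$. The other particles and holes have total energy $O(\delta)$, whence $\sum_{s\neq s_0}|w_s|=O(\delta)$. Since $(p\circ x_J)'\geq1/(CN)$, their distances to the endpoints $s_\pm$ add up to $O(N\delta)$.

Now attach $s_0$ to the side $+$, so that $w_{s_0}\in[0,2\pi\rho]$. As $k$ is interior to this interval, \eqref{eq:ph} forces $a=b_-$ and $x_J(s_0)=t+O(\delta)$. Push the points of $J\cup\{s_0\}$ towards the middle of $\Sigma$ until they are consecutive. The lowest one arrives at $a$, so the result is $\Bc$, and the displacements form two partitions $\alpha,\beta$.

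Among the sets of sites above the middle of $\Sigma$, the sum $\sum(s-s_+)$ is smallest for the upper half of $\Sigma$. For the upper half of $J\cup\{s_0\}$ it exceeds this minimum by $O(N\delta)$, and pushing lowers it by $|\alpha|$. Hence $|\alpha|=O(N\delta)$, and likewise for $\beta$. The momentum gives $s_0=s_*$. The pair is unique because $s_*$ is the only vacant site far from both ends of $\Bc$.
\end{proof}

\section{Asymptotics of the form factors}

We now estimate $W(J)=|\langle\Phi_J,O_\tau\Psi\rangle|^2$ for $J=J(\alpha,\beta)$. Write $V$ for the Vandermonde product and $\Cc(x,y)=V(x)^2V(y)^2/\prod_{i,j}(x_i-y_j)^2$. Let
\[
R_J(z)=\frac{\prod_s(z-\mu_s)}{\prod_j(z-\lambda_j)},\qquad r_j=\operatorname*{Res}_{\lambda_j}R_J,\qquad d_J(z)=\frac{R_J(z-ic)-R_J(z+ic)}i.
\]
Put $K_N(x,y)=K(x-y)$ if $\tau=1$, and $K_N(x,y)=K(x-y)-K(\lambda_N-y)$ if $\tau\leq0$. Let $\Lambda$ be the matrix with entries $d_J(\lambda_j)\delta_{jl}-r_jK_N(\lambda_j,\lambda_l)$, where $j,l\leq N$ if $\tau=1$ and $j,l\leq N-1$ if $\tau\leq0$. Let $\mathcal G_J$ be the Gaudin matrix, with entries $\xi_J'(\mu_s)\delta_{ss'}-K(\mu_s-\mu_{s'})$. The known determinant formulas, divided by the Gaudin--Korepin norms \cite{Kor}, read
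\begin{equation}\label{eq:det}
W(J)=c_\tau\,\frac{(\det\Lambda)^2\,\Cc(\lambda,\mu)}{\det\mathcal G_I\det\mathcal G_J}\,\frac{\prod_{j,l}|\lambda_j-\lambda_l+ic|}{\prod_{s,s'}|\mu_s-\mu_{s'}+ic|},\qquad c_{\pm1}=c^{\pm1},\quad c_0=k_N^2.
\end{equation}
See \cite{Sla,CC} for $\tau=0$, \cite[(38)--(41)]{CCS} for $\tau=-1$, and \cite[Theorem 2.2]{Koz11} for $\tau=1$. The last reference also justifies the continuum limit in the algebraic Bethe ansatz.

We call $k$ \emph{regular} if none of $G(q)$, $G(-q)$, $G(t)$ is an integer. Define
\[
s_\alpha(z)=\prod_{\square\in\alpha}\frac{z+\ct(\square)}{\mathrm{hook}(\square)},\qquad\Ec(\alpha)=\frac1N\sum_{\square\in\alpha}\log\frac{3N}{1+|\ct(\square)|},
\]
and the state-dependent parameters
\[
\hat\nu_+=1-G_J(\lambda_N)=\nu_++O(\eta),\qquad\hat\nu_-=\tau+G_J(\lambda_1)=\nu_-+O(\eta).
\]

\begin{proposition}\label{prop:ff}
Let $k$ be regular. Uniformly as $\eta\to0$,
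\[
W(J(\alpha,\beta))=(A_0+o(1))\,N^{-1-\hat\nu_+^2-\hat\nu_-^2}\,s_\alpha(\hat\nu_+)^2\,s_\beta(\hat\nu_-)^2\,e^{O(\Ec(\alpha)+\Ec(\beta))}.
\]
Here $A_0$ is a positive multiple of $D(t)^2$, where $D(t)$ is the Fredholm determinant defined in Step 5 below.
\end{proposition}

The splitting into a smooth and a discrete factor follows \cite{Sla,KKMST1}. What we add is the uniformity in the partitions.

\begin{proof}
We argue along an arbitrary sequence with $\eta\to0$, which forces $N\to\infty$. The limits will not depend on the sequence. We first assume that no $G_J(\lambda_j)$ is an integer.

\emph{Step 1: the smooth factor.} Taking arguments in $R_J(x-ic)$ gives, near the real axis,
\begin{equation}\label{eq:d}
d_J=2a_J\sin\pi G_J,\qquad a_J(z)=\exp\Big(\tfrac12\sigma_J\big(\log((z-\cdot)^2+c^2)\big)\Big).
\end{equation}
In $\Cc(\lambda,\mu)$ we change variables by $\xi_J/2\pi$. This sends $\mu_s$ to $s$ and $\lambda_j$ to $y_j=j-\frac{N+1}2+F_J(\lambda_j)$. Since $\sigma_J$ has mass $\tau$, formula \eqref{eq:det} becomes
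\begin{equation}\label{eq:split}
W(J)=\frac{c_\tau}{(2\pi)^\tau}\Big(\frac{2\pi}L\Big)^{\tau^2}\mathcal D_J\,D_J^2\times\frac{e^{-\sigma_J\otimes\sigma_J(\log\Xi_J)}}{\gamma_I\gamma_J}\prod_{j=1}^N\frac{\xi_J'(\lambda_j)}{\xi_I'(\lambda_j)},
\end{equation}
where
\begin{gather*}
\mathcal D_J=\Cc(y,J)\prod_{j=1}^N\frac{\sin^2\pi G_J(\lambda_j)}{\pi^2},\qquad D_J=\frac{\det\Lambda}{\prod_{j=1}^Nd_J(\lambda_j)},\\
\Xi_J(x,x')=|x-x'+ic|\,\frac{\xi_J(x)-\xi_J(x')}{L(x-x')},\qquad\gamma_J=\frac{\det\mathcal G_J}{\prod_s\xi_J'(\mu_s)}.
\end{gather*}
By Proposition~\ref{prop:stable}, $\log\Xi_J$ converges with all its derivatives, so the exponential has a positive limit. The measure $\sum_s\delta_{\mu_s}/\xi_J'(\mu_s)$ converges weakly to $dx/2\pi$ on $[-q,q]$. By the Fredholm expansion and Hadamard's inequality, $\gamma_J$ and $\gamma_I$ tend to $\det(1-\Kc)>0$. The last product is $\prod_j(1+2\pi F_J'(\lambda_j)/\xi_I'(\lambda_j))$, which tends to $e^{F(q)-F(-q)}$.

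\emph{Step 2: the block.} Let $\mathcal D_\Bc$ be defined as $\mathcal D_J$, with the same $y_j$ but with $\Cc(y,\Bc)$ in place of $\Cc(y,J)$. Put $f_j=\tau+G_J(\lambda_j)$, $g_j=1-G_J(\lambda_j)$, $j^*=N+1-j$ and $\chi=1+\tau=f_j+g_j$. Then $y_j-b_-+1=j+f_j$ and $b_+-y_j+1=j^*+g_j$. The reflection formula gives
\[
\mathcal D_\Bc^{1/2}=\prod_{j<l}\Big(1+\frac{f_l-f_j}{l-j}\Big)\prod_{j=1}^N\left|\frac{\Gamma(j)\,\Gamma(j^*)}{\Gamma(j+f_j)\,\Gamma(j^*+g_j)}\right|\ \prod_{i=1}^\chi\Gamma(N+i).
\]
We have $|f_l-f_j|\leq C|l-j|/N$, and $f_j$ converges uniformly to a smooth function of $j/N$. With $\psi_0=\Gamma'/\Gamma$, the logarithm of the first product is
\[
\sum_jf_j\big(\psi_0(j)-\psi_0(j^*)\big)-\frac12\sum_{j<l}\Big(\frac{f_l-f_j}{l-j}\Big)^2+O(1/N),
\]
and the double sum is a convergent Riemann sum. Next,
\[
\log|\Gamma(j)/\Gamma(j+f_j)|=-f_j\psi_0(j)-\frac{f_j^2}{2j}+O(j^{-2}).
\]
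The remainder is uniform and converges for each $j$, because $f_j\to\nu_-\notin\Z$. Also $\sum_jf_j^2/j-f_1^2\log N$ converges, again by a Riemann sum. The same holds for $g_j$ and $j^*$. The linear terms add up to $-\chi\sum_j\psi_0(j)=-\chi(N\log N-N+\frac12)+o(1)$. By Stirling's formula, $\sum_{i\leq\chi}\log\Gamma(N+i)-\chi(N\log N-N)-\frac{\chi^2}2\log N$ converges. As $f_1=\hat\nu_-$ and $g_N=\hat\nu_+$, we obtain
\[
\mathcal D_\Bc=(C_1+o(1))\,N^{\chi^2-\hat\nu_+^2-\hat\nu_-^2},\qquad C_1>0.
\]

\emph{Step 3: the partitions.} The ratio $V(\tilde J)/V(\Bc)$ is the dimension of the representation $[\alpha,\beta]_{n+1}$. Telescoping in Weyl's formula, it equals
\[
s_\alpha(n+1)\,s_\beta(n+1)\prod_{\square\in\alpha,\ \square'\in\beta}\Big(1-\frac1{(n+1+\ct(\square)+\ct(\square'))^2}\Big),
\]
and the last product is $\exp O(|\alpha||\beta|/N^2)$. Let $Y(s)=\prod_j(s-y_j)$. By \eqref{eq:box}, a box of $\alpha$ with content $x$ multiplies $1/\prod_sY(s)$ by
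\[
\frac{Y(b_++x)}{Y(b_++x+1)}=\frac{\hat\nu_++x}{n+1+x-f_1}\prod_{j=1}^{N-1}\Big(1+\frac{e_j}{i-j+g_{j+1}}\Big),\qquad i=N+x,\quad e_j=g_j-g_{j+1}.
\]
Here $e_j=O(1/N)$ and $|e_j-e_l|\leq C|j-l|/N^2$. When $|i-j|$ is bounded, $g_{j+1}=\nu_++O(\eta)$ stays away from $\Z$. So the logarithm of the product is $\sum_{j\neq i}e_j/(i-j)+O(1/N)$.

If $x<0$, we pair the indices $j=i\pm m$ for $0<m<|x|$, and these pairs contribute $O(|x|/N^2)$ in total. For either sign of $x$, the remaining terms contribute $O\big(N^{-1}\log\frac{3N}{1+|x|}\big)$. The boxes of $\beta$ are symmetric. Hence
\[
\Cc(y,\tilde J)=\Cc(y,\Bc)\,s_\alpha(\hat\nu_+)^2\,s_\beta(\hat\nu_-)^2\,e^{O(\Ec(\alpha)+\Ec(\beta))}.
\]

\emph{Step 4: the hole.} Removing $s_*$ multiplies $\Cc(y,\tilde J)$ by the square of $Y(s_*)/\prod_{s\in J}(s_*-s)$. Let now $i=s_*-b_-+1$, so that $i/N$ has a limit in $(0,1)$ and $\lambda_i\to t$. By \eqref{eq:box}, the modulus of this ratio is
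\[
e^{O(\eta)}\,|f_i|\prod_{j\leq N,\ j\neq i}\Big|1-\frac{f_j}{i-j}\Big|\ \prod_{j=N+1}^{N+\chi}\frac1{j-i}.
\]
For bounded $j-i$ we have $f_j\to\tau+G(t)\notin\Z$. So $\sum_{j\neq i}\big(\log|1-\frac{f_j}{i-j}|+\frac{f_j}{i-j}\big)$ converges, by dominated convergence. The sum $\sum\frac{f_j}{i-j}=\sum\frac{f_j-f_i}{i-j}+f_i\sum\frac1{i-j}$ converges too. The modulus is thus $(C_2+o(1))N^{-\chi}$ with $C_2>0$. Since $\chi^2-2\chi-\tau^2=-1$, we obtain the announced power of $N$.

\emph{Step 5: the determinant.} Let $\mf_J(\varphi)=\sum_j\varphi(\lambda_j)\,r_j/d_J(\lambda_j)$. For $\tau=1$,
\begin{equation}\label{eq:fred}
D_J=\sum_{r\geq0}\frac{(-1)^r}{r!}\,\mf_J^{\otimes r}\big(\det[K_N(z_i,z_j)]_{i,j\leq r}\big).
\end{equation}
For $\tau\leq0$ the same series equals $d_J(\lambda_N)D_J$.

By Proposition~\ref{prop:stable}, $R_J\to R=\exp\sigma(\log(z-\cdot))$ locally uniformly off $[-q,q]$. In the $c/4$-neighborhood $\mathcal U$ of $[-q,q]$, the functions $a_J,G_J,d_J$ converge uniformly to limits $a,G,d$, with $d=2a\sin\pi G$. By regularity, $d$ does not vanish at $\pm q$ or $t$. Choose a loop $\mathscr C\subset\mathcal U$ around $[-q,q]$, so thin that all zeros of $d$ on or inside it lie in $(-q,q)$. Let $\mathscr C'$ be a union of small circles around these zeros.

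Put $X=\xi_I/2\pi-\frac{N+1}2$. In a small disc $|z-z_0|\leq\epsilon$ around such a zero, consider
\[
\hat R_J=R_J\,\frac{\sin\pi X}{\sin\pi(X+G_J)}.
\]
Since $\operatorname{Re}K>0$ for $|\operatorname{Im}z|<c$, admissible functions satisfy $|\operatorname{Im}\xi(z)|\geq L|\operatorname{Im}z|$ there. The zeros of the two sines in the disc are therefore real and simple, and they are exactly the $\lambda_j$ and the $\mu_s$. So $\hat R_J$ is holomorphic and zero-free, and it tends to $Re^{i\pi G}$ in the upper half-disc.

The same inequality shows that $\cot\pi X$ and $\cot\pi(X+G_J)$ equal $\mp i+O(1/(N|\operatorname{Im}z|))$ for $\pm\operatorname{Im}z>0$. With the $C^1$ bound on $\sigma_J$, this gives $\hat R_J'/\hat R_J=O(|\operatorname{Im}z|^{-2})$. By the maximum principle, $((z-z_0)^2-\epsilon^2)^2\hat R_J'/\hat R_J$ is bounded in the disc. By Vitali's theorem, $\hat R_J$ converges locally uniformly in the disc to some $\hat R$. Now
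\begin{equation}\label{eq:Rd}
\frac{R_J}{d_J}=\frac{\hat R_J\cos\pi G_J}{d_J}+\frac{\hat R_J\cot\pi X}{2a_J},
\end{equation}
and the zeros of $d_J$ inside $\mathscr C$ eventually lie inside $\mathscr C'$. For $\varphi$ holomorphic in $\mathcal U$, the residue theorem gives
\begin{equation}\label{eq:m}
\mf_J(\varphi)=\frac1{2\pi i}\oint_{\mathscr C}\frac{R_J}{d_J}\,\varphi-\frac1{2\pi i}\oint_{\mathscr C'}\frac{\hat R_J\cos\pi G_J}{d_J}\,\varphi.
\end{equation}
The integrands converge uniformly, and we call $\mf$ the limiting functional. By Hadamard's inequality, the $r$-th term of \eqref{eq:fred} is at most $C^rr^{r/2}/r!$. Hence $D_J$ converges. Its limit $D(t)$ is the series \eqref{eq:fred} with $\mf$ and $q$ in place of $\mf_J$ and $\lambda_N$, divided by $d(q)$ if $\tau\leq0$.

It remains to allow $G_J(\lambda_j)\in\Z$, which can only happen for $\lambda_j$ inside $\mathscr C'$. At fixed $N,L,J$, the number $G_J(\lambda_j)$ is real analytic in $c$. It is not an integer for large $c$: it tends to $-\tau/2$, and for $\tau=0$ it is equivalent to $-k_N/(\pi c)$. So \eqref{eq:split} extends to the excluded case by continuity in $c$, with $\mathcal D_J$ given by the products of Steps 2--4 and $\mf_J$ by \eqref{eq:m}. The estimates only used these expressions.
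\end{proof}

\section{Random partitions with a variable parameter}

Let $B_m(x)=x(x+1)\cdots(x+m-1)/m!$. The Cauchy identity for Schur functions gives
\begin{equation}\label{eq:cauchy}
\sum_{\alpha\vdash m}s_\alpha(z)s_\alpha(z')=B_m(zz').
\end{equation}
For real $\nu\neq0$, the \emph{$z$-measure} $\Ms^\nu(\alpha)=s_\alpha(\nu)^2/B_{|\alpha|}(\nu^2)$ is thus a probability on the partitions of each given size. For $T\leq|\alpha|$, let $\alpha^T$ be the shape formed by the entries $1,\dots,T$ in a uniform standard tableau of shape $\alpha$. Put $\alpha^T=\alpha$ for $T>|\alpha|$. The $z$-measures are \emph{coherent} \cite{KOV,BO}: if $\alpha\vdash m$ has law $\Ms^\nu$ and $T\leq m$, then $\alpha^T\vdash T$ has law $\Ms^\nu$.

To control the error in Proposition~\ref{prop:ff}, we set $\Theta(\varnothing)=0$ and
\[
\Theta(\alpha)=\frac1{|\alpha|}\sum_{\square\in\alpha}\log\frac{|\alpha|}{1+|\ct(\square)|}\geq0.
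\]

\begin{theorem}\label{thm:z}
Let $\mathcal I_\pm$ be compact intervals not containing $0$, let $m_\pm\geq0$, and let $\zeta\leq1$. Let $\hat\nu_\pm$ be $\zeta$-Lipschitz functions of the pair $\alpha\vdash m_+$, $\beta\vdash m_-$, with values in $\mathcal I_\pm$. Then the weights $\Q(\alpha,\beta)=\Ms^{\hat\nu_+(\alpha,\beta)}(\alpha)\,\Ms^{\hat\nu_-(\alpha,\beta)}(\beta)$ satisfy
\[
\Big|\sum_{\alpha,\beta}\Q(\alpha,\beta)-1\Big|\leq C\zeta,\qquad\sum_{\alpha,\beta}\Q(\alpha,\beta)\big(e^{\Theta(\alpha)/10}+e^{\Theta(\beta)/10}\big)\leq C,
\]
where $C$ depends only on $\mathcal I_\pm$.
\end{theorem}

The proof balances two lemmas. The measure on partitions of $T$ is only logarithmically sensitive to $\nu$, whereas the first $T$ boxes already determine $\kappa_\alpha$ up to $T^{-1/2}$. We write $\rk(\alpha)$ for the number of boxes of content zero.

\begin{lemma}\label{lem:sup}
Let $\mathcal I$ be a compact interval not containing $0$, and put $l_m=\log(m+2)$. With sums over $\alpha\vdash m$ and suprema over $\nu\in\mathcal I$,
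\[
\sum\sup\Ms^\nu(\alpha)\leq Cl_m,\qquad\sum\sup|\partial_\nu\Ms^\nu(\alpha)|\leq Cl_m^2,\qquad\sum\rk(\alpha)\sup\Ms^\nu(\alpha)\leq Cl_m^2.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be complex, within distance $\epsilon/l_m$ of $\mathcal I$ for a small fixed $\epsilon$. By \eqref{eq:cauchy},
\[
\sum_\alpha|\Ms^\nu(\alpha)|=\frac{B_m(|\nu|^2)}{|B_m(\nu^2)|}\leq\prod_{j=0}^{m-1}\Big(1+\frac{2(\operatorname{Im}\nu)^2}{\operatorname{Re}(\nu^2)+j}\Big)\leq C.
\]
Cauchy's formula on the boundary of this neighborhood gives the first two bounds.

For $\nu\in\mathcal I$ and $b=\max_{\mathcal I}|\nu|$, we have $2^{\rk(\alpha)}s_\alpha(\nu)^2\leq|s_\alpha(\nu+ib)|^2$. Cauchy's formula on a fixed loop around $\mathcal I+ib$, together with \eqref{eq:cauchy}, yields $\sum2^{\rk(\alpha)}\sup\Ms^\nu(\alpha)\leq(m+2)^{C_0}$. The third bound follows from $\rk\leq Cl_m+2^{\rk}(m+2)^{-C_0}$.
\end{proof}

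\begin{lemma}\label{lem:conc}
For any $\alpha$, any $T\geq1$ and any real Lipschitz function $f$ on $[-1,1]$,
\[
\E|\kappa_{\alpha^T}(f)-\kappa_\alpha(f)|\leq C(\|f\|_\infty+\mathrm{Lip}f)\,T^{-1/2}.
\]
In particular, $\E\,\dist(\alpha^T,\alpha)\leq CT^{-1/2}$.
\end{lemma}

\begin{proof}
Let $m=|\alpha|\geq2$ and $T\leq m$. In the spirit of \cite{Bia}, we work in the irreducible representation of $S_m$ indexed by $\alpha$, with its normalized trace $\tr$ and the associated norm $\|\cdot\|_2$. The Jucys--Murphy element $X_j=\sum_{i<j}(i\,j)$ acts on the basis vector of a standard tableau by the content of the entry $j$ \cite{OV}. So $\kappa_{\alpha^T}(f)$ has the spectral law of $\frac1T\sum_{j\leq T}f(X_j/T)$.

Let $Y_j=\frac1m\sum_{i\neq j}(i\,j)$. If $x\in[-1,1]$ is the trace of a $3$-cycle, then
\[
\Big\|\sum_{i\neq j}a_i\,(i\,j)\Big\|_2^2=x\Big(\sum a_i\Big)^2+(1-x)\sum a_i^2
\]
for real $a_i$, whence $\|X_j/j-Y_j\|_2^2\leq5/j$. On Hermitian matrices, $f$ is Lipschitz for $\|\cdot\|_2$ with the same constant. We may thus replace $f(X_j/T)$ by $f(jY_j/T)$, at a cost $O(T^{-1/2}\mathrm{Lip}f)$.

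Put $f_j(y)=f(jy/T)-\tr f(jY_1/T)$. The operator $\sum_{i=1}^mf_l(Y_i)$ commutes with $S_m$ and has trace zero, so it vanishes. By conjugation, $\tr(f_j(Y_j)f_l(Y_i))$ is the same for all $i\neq j$. Hence $|\tr(f_j(Y_j)f_l(Y_l))|\leq4\|f\|_\infty^2/(m-1)$ for $j\neq l$, and $\|\frac1T\sum_{j\leq T}f_j(Y_j)\|_2^2\leq8\|f\|_\infty^2/T$.

Up to the announced error in $L^2$, the variable $\kappa_{\alpha^T}(f)$ therefore equals $\int_0^1\tr f(yY_1)\,dy$. This number does not depend on $T$, and we compare with $T=m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:z}]
\emph{Step 1.} By McShane's formula and truncation, extend $\hat\nu_\pm$ to $\zeta$-Lipschitz functions of all pairs of partitions, with values in $\mathcal I_\pm$. Let $\Q_T$ be given by the same formula as $\Q$, on pairs of sizes $\min(T,m_\pm)$. Let $\Pi_T$ be the Markov kernel $(\alpha,\beta)\mapsto(\alpha^T,\beta^T)$, with independent tableaux. Apply coherence with the parameters frozen at $(\alpha',\beta')$:
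\[
\Q_T(\alpha',\beta')=\sum_{\alpha,\beta}\Ms^{\hat\nu_+(\alpha',\beta')}(\alpha)\,\Ms^{\hat\nu_-(\alpha',\beta')}(\beta)\,\Pi_T(\alpha,\beta;\alpha',\beta'),
\]
where the sum is over pairs of sizes $\min(2T,m_\pm)$. The measure $\Q_{2T}\Pi_T$ is the same sum with the parameters evaluated at $(\alpha,\beta)$. By the mean value theorem and the two lemmas,
\[
\|\Q_{2T}\Pi_T-\Q_T\|_{\ell^1}\leq C\zeta\,l_{2T}^3\,T^{-1/2}.
\]
Markov kernels contract $\ell^1$, we have $\Pi_{2T}\Pi_T=\Pi_T$, and $\Q_T=\Q$ for large $T$. Summing over dyadic scales gives
\begin{equation}\label{eq:tele}
\|\Q\Pi_T-\Q_T\|_{\ell^1}\leq C\zeta\,T^{-1/3}.
\end{equation}
As $\Q_1$ has mass $1$, the case $T=1$ is the first assertion.

\emph{Step 2.} Let $1/m_+\leq x\leq1$, and let $T$ be the power of $2$ in $(\frac1{2x},\frac1x]$. The function $f(y)=\min(1,(2-T^{1/4}|y|)_+)$ equals $1$ on $[-x,x]$. A partition $\gamma\vdash T$ has at most $\rk(\gamma)$ boxes of each content, so $\kappa_\gamma(f)\leq5T^{-1/4}\rk(\gamma)$. Using Lemma~\ref{lem:conc}, then \eqref{eq:tele}, then Lemma~\ref{lem:sup},
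\[
\sum\Q(\alpha,\beta)\,\kappa_\alpha([-x,x])\leq CT^{-1/4}+\sum\Q_T(\gamma,\gamma')\,\kappa_\gamma(f)\leq Cl_T^3\,T^{-1/4}\leq Cx^{1/5}.
\]
By Jensen's inequality,
\[
e^{\Theta(\alpha)/10}\leq\int\Big(|y|+\frac1{m_+}\Big)^{-1/10}d\kappa_\alpha(y)\leq C\sum_xx^{-1/10}\kappa_\alpha([-x,x]),
\]
where $x$ runs over the powers of $2$ in $[1/m_+,1]$. This gives the second assertion for $\alpha$, and $\beta$ is symmetric.
\end{proof}

\section{The threshold law}

We can now state and prove the detailed version of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:detailed}
Let $c,\rho>0$, $\tau\in\{-1,0,1\}$, $k\in(0,2\pi\rho)$, and let $k_N=k+O(1/N)$ belong to $\frac{2\pi}L\Z$. Then $S_N^\tau(k_N,\omega)=0$ for $\omega<\omega_0(k)-C/N$. Suppose further that $k$ is regular and $D(t)\neq0$, which excludes finitely many $k$. As $\delta\to0$ and $N\delta\to\infty$,
\[
S_N^\tau(k_N,\omega_0(k)+\delta)\sim A_\tau(k)\,\delta^\Delta,\qquad A_\tau(k)=\frac{A_0}{\rho\,(2\pi\rho)^\Delta\,\Gamma(1+\Delta)\,(v_F-u)^{\nu_+^2}(v_F+u)^{\nu_-^2}}>0,
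\]
where $\Delta=\Delta_\tau(k)$ is given by \eqref{eq:exponent}, and $A_0$ by Proposition~\ref{prop:ff}.
\end{theorem}

The iterated limit of Theorem~\ref{thm:main} follows. Indeed, if it failed, it would fail along a sequence with $\delta_i\to0$ and $N_i\geq i/\delta_i$.

\begin{proof}
The finiteness of the excluded set is Proposition~\ref{prop:nonzero}.

\emph{Step 1.} By Proposition~\ref{prop:loc}, only states $J(\alpha,\beta)$ with $\eta=O(\delta)$ contribute. For $\delta=1/N$, the third item of Proposition~\ref{prop:stable} gives the first assertion. When $\delta\to0$ and $N\delta\to\infty$, the error in that item is $o(\delta)$. The response then lies between two sums $L\sum W(J(\alpha,\beta))$, taken over all pairs whose sizes satisfy
\begin{equation}\label{eq:triangle}
(v_F-u)m_++(v_F+u)m_-\leq(1\pm o(1))\frac{L\delta}{2\pi}.
\end{equation}

\emph{Step 2.} Fix such sizes $m_\pm$. The logarithmic derivative of $x\mapsto N^{-x}B_m(x)$ is $O(\log\frac{3N}{1+m})$ on compact subsets of $(0,\infty)$, for $m\leq N$. Hence
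\[
N^{-\hat\nu_+^2}s_\alpha(\hat\nu_+)^2=\Ms^{\hat\nu_+}(\alpha)\,N^{-\nu_+^2}B_{m_+}(\nu_+^2)\Big(\frac{3N}{1+m_+}\Big)^{O(\delta)},
\]
and likewise for $\beta$. By Proposition~\ref{prop:stable}, the functions $\hat\nu_\pm$ are $O(\delta)$-Lipschitz and stay close to $\nu_\pm\neq0$. Moreover $\Ec(\alpha)\leq\eta\log(3/\eta)+\eta\,\Theta(\alpha)$. Theorem~\ref{thm:z} and the inequality $|e^x-1|\leq|x|e^{|x|}$ give $\sum\Q\,e^{O(\Ec(\alpha)+\Ec(\beta))}=1+o(1)$. By Proposition~\ref{prop:ff}, uniformly in $m_\pm$,
\[
\sum_{\alpha\vdash m_+,\ \beta\vdash m_-}W(J(\alpha,\beta))=(A_0+o(1))\,N^{-1-\Delta}\prod_\pm B_{m_\pm}(\nu_\pm^2)\Big(\frac{3N}{1+m_\pm}\Big)^{O(\delta)}.
\]

\emph{Step 3.} Put $1+m_\pm=x_\pm L\delta/2\pi$. The last factor is $(C/(\delta x_\pm))^{O(\delta)}$. It tends to $1$ for fixed $x_\pm$, and it is eventually bounded by $Cx_\pm^{-\nu_\pm^2/2}$. As $B_m(x)\sim m^{x-1}/\Gamma(x)$, dominated convergence shows that both sums over \eqref{eq:triangle} are equivalent to
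\[
\frac{A_0}\rho\Big(\frac\delta{2\pi\rho}\Big)^\Delta\iint\frac{x_+^{\nu_+^2-1}x_-^{\nu_-^2-1}}{\Gamma(\nu_+^2)\Gamma(\nu_-^2)}\,dx_+dx_-,
\]
where $x_\pm>0$ and $(v_F-u)x_++(v_F+u)x_-\leq1$. Dirichlet's integral gives the result.
\end{proof}

\begin{remark}
Since $\phi(x,y)$ decreases in $y$, we have $F<0$ for $\tau=0$, and so $\Delta_0(k)>1$. Any finite coupling thus removes the jump that the structure factor has at its threshold when $c=\infty$. In contrast, $\Delta_{-1}(k)$ tends to $\frac12+2U(q)^2<1$ as $k\to0$, with $U$ as in the appendix. At small momenta, the hole spectral function is therefore unbounded at the threshold.
\end{remark}

\appendix

\section{Non-vanishing of the amplitude}

\begin{proposition}\label{prop:nonzero}
For all but finitely many $t\in(-q,q)$, the momentum $k$ is regular and $D(t)\neq0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the limit $t\uparrow q$.} Let first $\tau=\pm1$. At $t=q$ we have $F=\tau U$, where $U=\frac12(\phi(\cdot,q)+\phi(\cdot,-q))$ is odd. Differentiating its equation gives
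\[
(1-\Kc)U'=\Big(\frac12-U(q)\Big)\frac{K(\cdot-q)+K(\cdot+q)}{2\pi}.
\]
So $U'$, and hence $U(q)$, has the sign of $\frac12-U(q)$. This forces $0<U(q)<\frac12$ and $U'>0$. It follows that $0<|G|<1$ on $[-q,q]$, and that $\tau\sigma=(\frac12-U(q))(\delta_q+\delta_{-q})+U'dx$ is a probability measure. Thus $\tau\operatorname{Im}R>0$ in the upper half-plane. By the Nevanlinna representation, $R$ is the sum of $\int\frac{dr(y)}{z-y}$ and of a polynomial, where $-\tau r$ is a positive measure on $[-q,q]$. The polynomial is zero if $\tau=-1$, and monic of degree one if $\tau=1$.

Let now $\tau=0$, and put $Q=(1-\Kc)^{-1}K(\cdot-q)/2\pi>0$. As $t\uparrow q$, we have $G/(q-t)\to-Q$ in $\mathcal U$, and
\[
\frac{R(z)-1}{q-t}\to\int\frac{dr(y)}{z-y},\qquad r=-\delta_q-Q\,\mathbf 1_{[-q,q]}\,dy.
\]

In all three cases, for $t<q$ close to $q$, the function $d$ has no zero in a fixed neighborhood of $[-q,q]$. So $k$ is regular, and $\mf$ reduces to the first integral in \eqref{eq:m}. As $t\uparrow q$, it converges to the measure $r/d_1$, where
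\[
d_1(x)=\int K(x-y)\,dr(y)-2c\,\mathbf 1_{\{\tau=1\}}.
\]
Suppose that the Fredholm determinant of this measure vanishes. Then there is a real continuous $f\neq0$ on $[-q,q]$ with
\[
d_1(x)f(x)=\int K(x-y)f(y)\,dr(y)-\gamma,
\]
where $\gamma=0$ if $\tau=1$, and $\gamma=\int K(q-y)f(y)\,dr(y)$ otherwise. For $\tau=1$ this is impossible at a maximum of $|f|$. For $\tau\leq0$, integration against $r$ gives $\gamma=0$. Then $f$ is constant by the maximum principle, and $\gamma=0$ forces $f=0$. Hence $D(t)\neq0$ for $t$ close to $q$.

\emph{Step 2: continuation in $t$.} The function $G(z)$ is holomorphic in $(z,t)\in\mathcal U^2$. By Step 1, none of $G(q),G(-q),G(t)$ is identically an integer, so only finitely many $t$ are irregular. The definition of $\sigma$ gives
\[
R(z)=\frac{(z-q)(z+q)^\tau}{z-t}\Big(\frac{z+q}{z-q}\Big)^{G(z)}\exp\int_{-q}^q\frac{F(y)-F(z)}{z-y}\,dy.
\]
For $g\in\Z$, let $R_g$ be this expression with the exponent $G(z)$ replaced by $g$, and let
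\[
T_g=\frac{(-1)^gR_g}{2\pi a\,(G-g)}.
\]
Near a point off $[-q,q]$ where $G=g$, the difference $R/d-T_g$ is holomorphic, because the poles in the variable $G$ cancel. The same holds for $\hat R\cos(\pi G)/d-T_g$ near such a point of $(-q,q)\setminus\{t\}$, since $\hat R=Re^{i\pi G}$ above the real axis. The limit of \eqref{eq:m} can therefore be rewritten as
\[
\mf(\varphi)=\frac1{2\pi i}\oint_{\mathscr C}\Big(\frac Rd-\sum_gT_g\Big)\varphi+\sum_g\ \sum_{z\in\{t,q,-q\}}\operatorname*{Res}_z(T_g\varphi),
\]
where $g$ runs over the integers with $|g|\leq\sup_{\mathcal U^2}|G|$.

The integrand no longer has poles at the zeros of $d$, so $\mathscr C$ can be chosen independent of $t$. The first term is then holomorphic for complex $t$ near $[-q,q]$. The second is a combination of derivatives of $\varphi$ of bounded order at three points, with coefficients meromorphic in $t$. Each determinant in \eqref{eq:fred} is divisible by the Vandermonde product of its variables. It is thus annihilated as soon as the second term acts on more than a fixed number of variables. With Hadamard's inequality, this shows that $D$ is meromorphic in a neighborhood of the closed interval $[-q,q]$. It is not identically zero by Step 1, so it has finitely many zeros in that interval.
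\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Bia} P. Biane. Representations of symmetric groups and free probability. \emph{Adv. Math.} 138 (1998), 126--181.

\bibitem{BO} A. Borodin and G. Olshanski. Distributions on partitions, point processes, and the hypergeometric kernel. \emph{Comm. Math. Phys.} 211 (2000), 335--358.

\bibitem{CC} J.-S. Caux and P. Calabrese. Dynamical density-density correlations in the one-dimensional Bose gas. \emph{Phys. Rev. A} 74 (2006), 031605.

\bibitem{CCS} J.-S. Caux, P. Calabrese and N. A. Slavnov. One-particle dynamical correlations in the one-dimensional Bose gas. \emph{J. Stat. Mech.} (2007), P01008.

\bibitem{CP} V. V. Cheianov and M. Pustilnik. Threshold singularities in the dynamic response of gapless integrable models. \emph{Phys. Rev. Lett.} 100 (2008), 126403.

\bibitem{Dor} T. C. Dorlas. Orthogonality and completeness of the Bethe ansatz eigenstates of the nonlinear Schroedinger model. \emph{Comm. Math. Phys.} 154 (1993), 347--376.

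\bibitem{GT} D. J. Gross and W. Taylor. Two-dimensional QCD is a string theory. \emph{Nuclear Phys. B} 400 (1993), 181--208.

\bibitem{IG} A. Imambekov and L. I. Glazman. Exact exponents of edge singularities in dynamic correlation functions of 1D Bose gas. \emph{Phys. Rev. Lett.} 100 (2008), 206805.

\bibitem{ISG} A. Imambekov, T. L. Schmidt and L. I. Glazman. One-dimensional quantum liquids: beyond the Luttinger liquid paradigm. \emph{Rev. Mod. Phys.} 84 (2012), 1253--1306.

\bibitem{KOV} S. Kerov, G. Olshanski and A. Vershik. Harmonic analysis on the infinite symmetric group. \emph{Invent. Math.} 158 (2004), 551--642.

\bibitem{KPKG} M. Khodas, M. Pustilnik, A. Kamenev and L. I. Glazman. Dynamics of excitations in a one-dimensional Bose liquid. \emph{Phys. Rev. Lett.} 99 (2007), 110405.

\bibitem{KKMST1} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras. The thermodynamic limit of particle-hole form factors in the massless XXZ Heisenberg chain. \emph{J. Stat. Mech.} (2011), P05028.

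\bibitem{KKMST2} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras. A form factor approach to the asymptotic behavior of correlation functions in critical models. \emph{J. Stat. Mech.} (2011), P12010.

\bibitem{KKMST3} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras. Form factor approach to dynamical correlation functions in critical models. \emph{J. Stat. Mech.} (2012), P09001.

\bibitem{Kor} V. E. Korepin. Calculation of norms of Bethe wave functions. \emph{Comm. Math. Phys.} 86 (1982), 391--418.

\bibitem{Koz11} K. K. Kozlowski. On form factors of the conjugated field in the non-linear Schr\"odinger model. \emph{J. Math. Phys.} 52 (2011), 083302.

\bibitem{Koz15} K. K. Kozlowski. Large-distance and long-time asymptotic behavior of the reduced density matrix in the non-linear Schr\"odinger model. \emph{Ann. Henri Poincar\'e} 16 (2015), 437--534.

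\bibitem{Koz21} K. K. Kozlowski. On singularities of dynamic response functions in the massless regime of the XXZ spin-1/2 chain. \emph{J. Math. Phys.} 62 (2021), 063507.

\bibitem{Lem} T. Lemoine. Large $N$ behaviour of the two-dimensional Yang--Mills partition function. \emph{Combin. Probab. Comput.} 31 (2022), 144--165.

\bibitem{LM} T. Lemoine and M. Ma\"ida. The central heat trace on large compact classical groups. arXiv:2511.08288.

\bibitem{Lieb} E. H. Lieb. Exact analysis of an interacting Bose gas. II. \emph{Phys. Rev.} 130 (1963), 1616--1624.

\bibitem{LL} E. H. Lieb and W. Liniger. Exact analysis of an interacting Bose gas. I. \emph{Phys. Rev.} 130 (1963), 1605--1616.

\bibitem{OV} A. Okounkov and A. Vershik. A new approach to representation theory of symmetric groups. \emph{Selecta Math.} 2 (1996), 581--605.

\bibitem{PWA} R. G. Pereira, S. R. White and I. Affleck. Exact edge singularities and dynamical correlations in spin-1/2 chains. \emph{Phys. Rev. Lett.} 100 (2008), 027206.

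\bibitem{PKKG} M. Pustilnik, M. Khodas, A. Kamenev and L. I. Glazman. Dynamic response of one-dimensional interacting fermions. \emph{Phys. Rev. Lett.} 96 (2006), 196405.

\bibitem{SPCI} A. Shashi, M. Panfil, J.-S. Caux and A. Imambekov. Exact prefactors in static and dynamic correlation functions of one-dimensional quantum integrable models: applications to the Lieb--Liniger model. \emph{Phys. Rev. B} 85 (2012), 155136.

\bibitem{Sla} N. A. Slavnov. Nonequal-time current correlation function in a one-dimensional Bose gas. \emph{Theoret. and Math. Phys.} 82 (1990), 273--282.

\bibitem{YY} C. N. Yang and C. P. Yang. Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction. \emph{J. Math. Phys.} 10 (1969), 1115--1122.

\end{thebibliography}

\end{document}
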